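\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\norm}[1]{\|#1\|}

\newtheorem{thm}{\sc Theorem}
\newtheorem{prop}{\sc Proposition}
\newtheorem{lemma}{\sc Lemma}
\newtheorem{fact}{\sc Fact}
\renewcommand{\thefact}{\Alph{fact}}
\theoremstyle{definition}
\newtheorem{defi}{\sc Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A short proof for $C^1$ lattice actions]{A short proof of finiteness for $C^1$ actions of higher-rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

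\begin{abstract}
We give a short proof of the theorem of Brown, Damjanovi\'c and Zhang that $C^1$ actions of higher-rank lattices have finite image in dimensions below the real rank, and in dimension equal to the rank if a volume is preserved. Uniform and non-uniform lattices are treated together. Decay of matrix coefficients and Kazhdan's property (T) take the place of Ratner's theorems, the invariance principle, cocycle superrigidity, strong property (T) and the H\"older case of the Hilbert--Smith conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Zimmer's conjecture predicts that a lattice in a higher-rank simple Lie group has no action with infinite image on a compact manifold of small dimension. It is a nonlinear counterpart of Margulis' superrigidity theorem \cite{Mar}. For $C^1$ actions on the circle it was proved by Ghys \cite{Ghys} and by Burger and Monod \cite{BuMo}.

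In higher dimensions the decisive progress is due to Brown, Fisher and Hurtado \cite{BFH1,BFH2,BFH3}, for actions of class $C^{1+\epsilon}$. Brown, Damjanovi\'c and Zhang \cite{BDZ} reached class $C^1$ in dimensions below the real rank, for uniform lattices and for $SL(n,\Z)$. The remaining lattices were added in \cite{BFH3}, and Gonen Cohen \cite{GC} carried the method over to $p$-adic groups. Very recently Lee and Miller \cite{LM}, inspired by work of Rodriguez Hertz and Wang \cite{RHW1}, used property (T) to pass from a measurable invariant metric to a continuous one. This settles the volume-preserving conjecture for smooth actions. Their theorem assumes an invariant measure and an action of class $C^r$ with $r\ge 10\lfloor \dim M/4\rfloor+9$, so it does not give the result of \cite{BDZ}.

The aim of this paper is to prove that result by a much shorter route, which never requires a uniform bound on the derivatives of the action. There are two ideas. The first is to use the unitary representation on $L^2(T^*M)$, which exists for every $C^1$ action. A single element with zero fiberwise Lyapunov exponents prevents the induced representation from having exponentially decaying matrix coefficients. So there is an invariant vector, and it yields an invariant measure and an invariant measurable metric at the same time.

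The second idea is to apply property (T) to difference quotients of measurable equivariant maps into $M$. These quotients are almost invariant vector fields, so they are close to a space of dimension at most $\dim M$. It follows that the compact group describing the measurable dynamics is a Lie group, with orbits of dimension at most $\dim M$.

Several ingredients have earlier sources. The choice of an element in the kernel of all fiberwise Lyapunov functionals comes from \cite{BDZ}, where it is attributed to Hurtado (see \cite{Can}). That a spectral gap forces products of matrices to grow is a classical principle \cite{Fur,Vir}. Zimmer used property (T) on bundles over $M$ to obtain invariant metrics \cite{Zim84}. He also proved discrete spectrum for volume-preserving actions of Kazhdan groups with a measurable invariant metric \cite{Zim91}, and our Lemma \ref{lem:discrete} is a version of that theorem for arbitrary invariant measures. Averaging over a bounded invariant neighborhood of the origin in each fiber also appears in \cite{LM}. Our exclusion of small subgroups is a measurable analogue of an argument of Bochner and Montgomery \cite{BoMo}; for real-analytic actions, Lie groups acting on measure algebras appear in \cite{RHW2}. The conclusion by a finite orbit and Thurston stability is as in \cite{Zim91,Ghys}.

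\section{Statement of the main results}

Throughout, $G$ is a connected real Lie group with simple Lie algebra $\mathfrak g$, finite center and real rank at least $2$. We use two numbers attached to $G$:
\begin{itemize}
\item $d(G)$, the least codimension of a proper subalgebra of the compact real form of $\mathfrak g_{\mathbb C}$;
\item $n(G)$, the least dimension of a nontrivial real representation of $\mathfrak g$.
\end{itemize}
The manifold $M$ is compact and may have boundary. The symbol $\vol$ denotes a measure on $M$ with positive continuous density.

\begin{thm}\label{thm:main}
Let $\Gamma<G$ be a lattice and $\alpha:\Gamma\to\Diff^1(M)$ a homomorphism. Suppose that one of the following holds:
\begin{enumerate}
\item $\dim M<\min(\rank_\R G,\,d(G))$;
\item $\dim M\le\min(\rank_\R G,\,d(G)-1)$ and $\alpha(\Gamma)\subset\Diff^1(M,\vol)$.
\end{enumerate}
Then $\alpha(\Gamma)$ is finite.
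\end{thm}

This is \cite[Theorem 1]{BDZ}, in the form for all lattices obtained in \cite{BFH3}. For $G=SL(n,\R)$ the conditions read $\dim M<n-1$ and, with an invariant volume, $\dim M\le n-1$.

If one allows cocycle superrigidity, the same proof gives the dimension bound conjectured by Zimmer in the volume-preserving case.

\begin{thm}\label{thm:vol}
Suppose that $G$ is linear, $\Gamma<G$ is a lattice and $\dim M<\min(n(G),d(G))$. Then every homomorphism $\Gamma\to\Diff^1(M,\vol)$ has finite image.
\end{thm}

For smooth actions this is contained in \cite[Theorem 1.6]{LM}. We do not know of an earlier proof in class $C^1$. Theorem \ref{thm:vol} plays no part in the proof of Theorem \ref{thm:main}.

\section{Review of the earlier proof, and outline of the argument}

The proof in \cite{BDZ} follows the three steps of \cite{BFH1}. The first shows that derivatives grow subexponentially, uniformly over $\Gamma\times M$. It uses the averaging arguments of \cite{BFH1,BFH2}, which rest on Ratner's theorems and on control of the escape of mass, then an extension of the Avila--Viana invariance principle \cite{AV}, and then cocycle superrigidity. The second step places $\alpha(\Gamma)$ in a compact Lie group, by strong property (T) and the H\"older case of the Hilbert--Smith conjecture. The third applies Margulis' theorems to that group.

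We replace the first two steps by Propositions \ref{prop:metric} and \ref{prop:lie}, whose conclusions hold only almost everywhere. Thurston's stability theorem makes up the difference in the third step. Apart from textbook material, the proof of Theorem \ref{thm:main} uses only the classical results stated below as Facts \ref{fact:T}--\ref{fact:Mackey}.

A subgroup of finite index in $\Gamma$ is again a lattice, so we may assume that $M$ is connected and that $m:=\dim M\geq1$. We write $\gamma x$ for $\alpha(\gamma)(x)$ and $D_x\gamma$ for the derivative.

\medskip
\noindent{\bf Step 1: An invariant measure and a measurable metric.}

\begin{defi}
Let $\mu$ be a $\Gamma$-invariant Borel probability measure on $M$. An \emph{invariant metric over $\mu$} is a Borel family of Euclidean norms $\norm{\cdot}_x$ on $T_xM$, defined on an invariant Borel set $M_0$ with $\mu(M_0)=1$, such that $\norm{D_x\gamma\, v}_{\gamma x}=\norm{v}_x$ for all $\gamma\in\Gamma$, $x\in M_0$ and $v\in T_xM$.
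\end{defi}

\begin{prop}\label{prop:metric}
Suppose that $m<\rank_\R G$, or that $m\le\rank_\R G$ and $\Gamma$ preserves $\vol$. Then $\Gamma$ preserves an absolutely continuous probability measure $\mu$ on $M$, and there is an invariant metric over $\mu$.
\end{prop}

This is proved in Section \ref{sec:metric}.

\medskip
\noindent{\bf Step 2: Property (T) and small subgroups.}

\begin{fact}[Kazhdan; see \cite{BHV}]\label{fact:T}
Every lattice in $G$ has property (T). A countable group $\Gamma$ with property (T) is finitely generated and has finite abelianization. Moreover, in any orthogonal representation $\cH$ of $\Gamma$, if $\norm{\gamma u_n-u_n}\to0$ for each $\gamma\in\Gamma$, then $\dist(u_n,\cH^\Gamma)\to0$, where $\cH^\Gamma$ is the space of invariant vectors.
\end{fact}

\begin{prop}\label{prop:lie}
Let a countable group $\Gamma$ with property (T) act on $M$ by $C^1$ diffeomorphisms. Let $\mu$ be an ergodic invariant probability measure over which there is an invariant metric. Then there are a compact Lie group $K$, a homomorphism $\Gamma\to K$ with dense image, and a closed subgroup $L<K$ with
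\[
\dim K/L\le \dim M,
\]
such that $(M,\mu)$ is measurably isomorphic, as a $\Gamma$-space, to $K/L$ with its Haar measure.
\end{prop}

This is proved in Section \ref{sec:lie}, which is independent of Section \ref{sec:metric}.

\medskip
\noindent{\bf Step 3: Margulis superrigidity and Thurston stability.}

The next statement is the usual consequence of the superrigidity and arithmeticity theorems. It is also the input to the last step of \cite{BFH1} and \cite{BDZ}.

\begin{fact}[Margulis \cite{Mar}; see {\cite[Section 7]{BFH1}}]\label{fact:Margulis}
Suppose that a lattice in $G$ has a homomorphism with dense image into a compact Lie group $K$. Then the Lie algebra of $K$ is a direct sum, possibly empty, of simple ideals, each isomorphic to a simple ideal of the compact real form of $\mathfrak g_{\mathbb C}$.
\end{fact}

\begin{fact}[Thurston \cite{Thu}]\label{fact:Thurston}
Let a finitely generated group with finite abelianization act by $C^1$ diffeomorphisms on a connected manifold. If all its elements fix a common point and have derivative equal to the identity there, then the action is trivial.
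\end{fact}

\begin{lemma}\label{lem:end}
Let $\Gamma<G$ be a lattice and suppose that $m<d(G)$. Suppose that $\Gamma$ preserves an absolutely continuous probability measure $\mu$, and that there is an invariant metric over almost every ergodic component of $\mu$. Then $\alpha(\Gamma)$ is finite.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:lie} to such a component, and let $\mathfrak k$, $\mathfrak l$ be the Lie algebras of $K$, $L$. If $\mathfrak l\ne\mathfrak k$, then one of the ideals $\mathfrak k_1$ in Fact \ref{fact:Margulis} is not contained in $\mathfrak l$, and
\[
m\ \ge\ \dim K/L\ \ge\ \dim \mathfrak k_1/(\mathfrak k_1\cap\mathfrak l)\ \ge\ d(G).
\]
This is excluded. So $K/L$ is finite and the component is carried by a finite orbit.

Thus the points with finite orbit form a set of positive volume. As $\Gamma$ is finitely generated, it has only countably many subgroups of finite index. One of them, say $\Gamma'$, therefore has a fixed point set of positive volume. Let $x$ be a Lebesgue density point of this set in the interior of $M$. Every direction at $x$ is a limit of directions of fixed points tending to $x$, so $D_x\gamma$ is the identity for all $\gamma\in\Gamma'$. By Facts \ref{fact:T} and \ref{fact:Thurston}, $\Gamma'$ acts trivially on the interior of $M$, and hence on $M$.
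\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In both cases $m<d(G)$ and Proposition \ref{prop:metric} applies. The set $M_0$ on which the resulting metric is defined has full measure for almost every ergodic component of $\mu$. Now use Lemma \ref{lem:end}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vol}]
Since $m<n(G)$, cocycle superrigidity \cite[Theorem 1.4]{FM} says that over each ergodic invariant probability measure the derivative cocycle is cohomologous to a cocycle with values in a compact group. So there is an invariant metric over each such measure. Apply Lemma \ref{lem:end} to the normalized volume.
\end{proof}

\section{Proof of Proposition \ref{prop:metric}}\label{sec:metric}

\subsection{Suspension spaces}

Let $F\subset G$ be a Borel fundamental domain for the right action of $\Gamma$. We identify $F$ with $G/\Gamma$ and denote by $\nu$ its Haar probability measure. For $g\in G$ and $\omega\in F$ write
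\[
g\omega=(g\cdot\omega)\,\beta(g,\omega),\qquad g\cdot\omega\in F,\quad\beta(g,\omega)\in\Gamma.
\]
For a $\Gamma$-space $Y$, let $Y^\alpha$ be the quotient of $G\times Y$ by the relation $(g\gamma,y)\sim(g,\gamma y)$. The group $G$ acts on it by left multiplication. As a Borel space $Y^\alpha=F\times Y$, and the action is
\[
g(\omega,y)=(g\cdot\omega,\ \beta(g,\omega)y).
\]

Let $\ell$ be a word length on $\Gamma$. The following is immediate for uniform lattices.

\begin{fact}[\cite{LMR}, {\cite[Section 2]{Sha}}]\label{fact:int}
The domain $F$ can be chosen so that $\ell(\beta(g,\cdot))\in L^1(\nu)$ for every $g\in G$.
\end{fact}

Fix such an $F$ and a smooth Riemannian metric on $M$. For an isomorphism $J$ of Euclidean spaces put
\[
\chi(J)=\log\max(\norm{J},\norm{J^{-1}}).
\]
Then $\chi\ge0$ and $\chi(JJ')\le\chi(J)+\chi(J')$. In particular $\chi(D_x\gamma)$ is at most a constant times $\ell(\gamma)$, and so
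\begin{equation}\label{eq:int}
\int\sup_{x\in M}\chi\big(D_x\beta(g,\omega)\big)\,d\nu(\omega)<\infty\qquad\text{for every } g\in G.
\end{equation}

Let $A\cong\R^{\rank_\R G}$ be a maximal connected split torus of $G$, and let $K_G$ be a maximal compact subgroup of $G$.

\begin{fact}[\cite{Cow}, {\cite[Theorem 1.1]{Oh}}]\label{fact:decay}
For each $a\in A\setminus\{e\}$ there are $C,\delta>0$ with the following property. If $\pi$ is a unitary representation of $G$ without nonzero invariant vectors and $v$ is fixed by $K_G$, then
\[
|\langle\pi(a^n)v,v\rangle|\le Ce^{-\delta n}\norm{v}^2\qquad\text{for all } n\ge0.
\]
\end{fact}

Such a vector $v$ is fixed by the center, so it makes no difference here whether $G$ is linear.

\subsection{An element with zero exponents}

The hypothesis of Proposition \ref{prop:metric} is used only in the next lemma.

\begin{lemma}\label{lem:zero}
There are $a\in A\setminus\{e\}$ and an $a$-invariant probability measure $\sigma$ on $M^\alpha$, projecting to $\nu$, such that
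\[
\lim_{n\to\infty}\frac1n\int\chi\big(D_x\beta(a^n,\omega)\big)\,d\sigma(\omega,x)=0.
\]
\end{lemma}

\begin{proof}
Let $\Fl$ be the compact bundle of complete flags in $TM$. The projection $\Fl^\alpha\to G/\Gamma$ is proper, so the probability measures on $\Fl^\alpha$ that project to $\nu$ form a nonempty compact convex set. The abelian group $A$ has fixed points in this set. Let $\hat\sigma$ be an extreme point of the set of fixed points. By Moore's theorem \cite{Moo}, $\nu$ is $A$-ergodic. Hence the normalized restriction of $\hat\sigma$ to any $A$-invariant set of positive measure again projects to $\nu$, and extremality shows that $\hat\sigma$ is $A$-ergodic.

Choose for each flag, in a Borel way, an orthonormal basis adapted to it. For $z\in\Fl^\alpha$ lying over $(\omega,x)$, let $J(g,z)$ be the matrix of $D_x\beta(g,\omega)$ in the bases at $z$ and $gz$. This is a cocycle with values in upper triangular matrices. The functions $c_i=\log|J_{ii}|$ are additive cocycles, integrable by \eqref{eq:int}. Therefore
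\[
\lambda_i(g)=\int c_i(g,z)\,d\hat\sigma(z),\qquad 1\le i\le m,
\]
are Borel homomorphisms $A\to\R$, that is, linear forms. If $\vol$ is invariant, then $\sum_i c_i=\log|\det J|$ is uniformly bounded, so $\sum_i\lambda_i=0$. Under either hypothesis the $\lambda_i$ span a space of dimension less than $\dim A$. Choose $a\ne e$ in their common kernel.

By the ergodic theorem, $\frac1n c_i(a^n,\cdot)$ converges in $L^1(\hat\sigma)$. For $g\in A$ the difference
\[
c_i(a^n,gz)-c_i(a^n,z)=c_i(g,a^nz)-c_i(g,z)
\]
is bounded in $L^1$. So the limit is $A$-invariant, and it equals the constant $\lambda_i(a)=0$.

It remains to deal with the entries above the diagonal. By subadditivity, $\Lambda=\lim\frac1n\int\chi(J(a^n,z))\,d\hat\sigma$ exists and is the infimum of the sequence. It does not change if $J$ is conjugated by the constant matrix $T=\mathrm{diag}(t,t^2,\dots,t^m)$. Hence, for every $n\ge 1$ and $0<t\le1$,
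\[
\Lambda\le\frac1n\int\chi\big(T^{-1}J(a^n,z)T\big)\,d\hat\sigma(z).
\]
The conjugation multiplies the $(i,j)$ entries of $J$ and $J^{-1}$ by $t^{j-i}$. The integrand is therefore at most $\chi(J(a^n,z))+\log m$, and it tends to $\max_i|c_i(a^n,z)|$ as $t\to0$. Letting $t\to0$ and then $n\to\infty$ gives $\Lambda=0$. Take for $\sigma$ the projection of $\hat\sigma$ to $M^\alpha$.
\end{proof}

\subsection{The cotangent bundle}

The group $\Gamma$ acts continuously on $T^*M$ by $\gamma(x,\xi)=(\gamma x,\xi\circ(D_x\gamma)^{-1})$. This action preserves the Liouville measure $\Leb=dx\,d\xi$, because the Jacobians on the base and on the fiber cancel. Let $B\subset T^*M$ be the bundle of closed unit balls, and let $a$, $\sigma$ be as in Lemma \ref{lem:zero}.

\begin{lemma}\label{lem:overlap}
For every $\epsilon>0$ there are $N\ge1$ and $c>0$ such that, for each $n\geq1$, the inequality
\[
\Leb\big(B\cap\beta(a^{Nn},\omega)^{-1}B\big)\ge c\,e^{-4m\epsilon Nn}
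\]
holds on a set of $\omega$ of $\nu$-measure at least $1/2$.
\end{lemma}

\begin{proof}
Choose $N$ such that $b=a^N$ satisfies $\int\chi(D_x\beta(b,\omega))\,d\sigma<\epsilon N$. For $0<\rho<1$ put
\[
\theta(\omega,x)=\sup_{\dist(x,y)<\rho}\chi\big(D_y\beta(b,\omega)\big),\qquad
\theta_n=\sum_{j=0}^{n-1}\theta\circ b^j .
\]
By continuity of the derivatives, \eqref{eq:int} and dominated convergence, we can fix $\rho$ so that $\int\theta\,d\sigma<\epsilon N$. By Markov's inequality, $\theta_n\le2\epsilon Nn$ on a set of $\sigma$-measure at least $1/2$.

Fix $(\omega,x)$ in this set and evaluate the functions $\theta_j$ at this point. Let $U\subset M$ be the open Riemannian ball with center $x$ and radius $\rho e^{-\theta_n}$. We claim that
\[
\chi\big(D_y\beta(b^j,\omega)\big)\le\theta_j\qquad\text{for all } y\in U,\ 0\le j\le n.
\]
This is clear for $j=0$. If it holds for some $j<n$, then $\beta(b^j,\omega)$ maps $U$ into the ball of radius $\rho e^{\theta_j-\theta_n}\le\rho$ about the image of $x$. The chain rule then gives it for $j+1$.

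By the case $j=n$, every covector based in $U$ with norm at most $e^{-\theta_n}$ lies in $B\cap\beta(b^n,\omega)^{-1}B$. These covectors have total measure at least $c\,e^{-2m\theta_n}$, where $c>0$ depends only on $M$ and $\rho$. The lemma follows because $\sigma$ projects to $\nu$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition \ref{prop:metric}]
The group $G$ preserves the Radon measure $\nu\times\Leb$ on $(T^*M)^\alpha$. Let $\pi$ be the associated unitary representation. Choose a compact set $F_0\subset F$ with $\nu(F_0)>7/8$, and put
\[
E=K_G\,(F_0\times B)\subset (T^*M)^\alpha.
\]
This set is compact, so $1_E$ is square integrable, and $1_E$ is fixed by $K_G$. Let $\delta$ be given by Fact \ref{fact:decay} for our element $a$, and apply Lemma \ref{lem:overlap} with $4m\epsilon<\delta$. The set $F_n=\{\omega\in F_0: a^{Nn}\cdot\omega\in F_0\}$ has measure greater than $3/4$, so
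\[
\langle\pi(a^{Nn})1_E,1_E\rangle\ \ge\ \int_{F_n}\Leb\big(B\cap\beta(a^{Nn},\omega)^{-1}B\big)\,d\nu(\omega)\ \ge\ \frac c4\,e^{-4m\epsilon Nn}.
\]
For large $n$ this exceeds the bound in Fact \ref{fact:decay}. Hence $\pi$ has a nonzero invariant vector. Its lift to $G\times T^*M$ is essentially independent of the first coordinate, and so gives a nonzero $\Gamma$-invariant function $\phi\in L^2(T^*M)$.

For suitable $t>0$ the set $W=\{|\phi|>t\}$ has finite positive measure. After changing it by a null set, we may assume that it is Borel and strictly invariant. Let $\mu$ be the normalized projection of $\Leb|_W$ to $M$. It is invariant and absolutely continuous. The set $M_0$ of points $x$ for which $W_x=W\cap T^*_xM$ has finite positive volume $|W_x|$ is invariant, and $\mu(M_0)=1$.

For $x\in M_0$, the function $\xi\mapsto|W_x\cap(W_x+\xi)|$ is a convolution of two $L^2$ functions, so it is continuous and vanishes at infinity. Therefore
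\[
O_x=\big\{\xi\in T_x^*M:\ |W_x\cap(W_x+\xi)|>\tfrac12|W_x|\big\}
\]
is a bounded open neighborhood of $0$, and
\[
\norm{v}_x^2=\frac1{|O_x|}\int_{O_x}\xi(v)^2\,d\xi
\]
defines a Euclidean norm on $T_xM$. It is Borel in $x$ by Fubini's theorem. The construction involves only ratios of volumes, so it commutes with linear isomorphisms. Since $W$ is invariant, so is the metric.
\end{proof}

\section{Proof of Proposition \ref{prop:lie}}\label{sec:lie}

Embed $M$ in a Euclidean space $(\R^q,|\cdot|)$, and let $P_x$ be the orthogonal projection onto $T_xM$. For $x\in M_0$, extend the invariant metric to $\R^q$ by $\norm{v}_x^2=\norm{P_xv}_x^2+|v-P_xv|^2$. Fix $x\in M_0$ and $\gamma\in\Gamma$. When distinct points $y,z\in M$ both tend to $x$, the mean value theorem in a chart gives
\begin{equation}\label{eq:C1}
\begin{aligned}
z-y&=P_x(z-y)+o(|z-y|),\\
\gamma z-\gamma y&=D_x\gamma\,P_x(z-y)+o(|z-y|).
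\end{aligned}
\end{equation}
By invariance of the metric it follows that
\begin{equation}\label{eq:ratio}
\norm{\gamma z-\gamma y}_{\gamma x}\big/\norm{z-y}_x\longrightarrow1 .
\end{equation}
We need no uniformity in $x$ or $\gamma$.

\subsection{Discrete spectrum}

\begin{lemma}\label{lem:discrete}
The finite-dimensional $\Gamma$-invariant subspaces span a dense subspace of $L^2(M,\mu)$.
\end{lemma}

\begin{proof}
For $r>0$, $x\in M_0$ and $y\in M$ put
\[
w_r(x,y)=(r+\norm{y-x}_x)^{-m},\qquad Z_r(x)=\norm{w_r(x,\cdot)}_{L^2(\mu)},\qquad u_r(x,y)=\frac{w_r(x,y)}{Z_r(x)} .
\]
We first check that $Z_r(x)\to\infty$ as $r\to0$, for almost every $x$. If $Z_r(x)$ stays bounded, there is an integer $j$ such that $\mu\{y:|y-x|\le r\}\le jr^{2m}$ for all $r>0$. For fixed $j$, the set of points with this property is covered by $O(r^{-m})$ balls of radius $r$ centered in it. Its measure is thus $O(r^m)$ for all small $r$, so it is null.

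Fix $x$ with $Z_r(x)\to\infty$, and $\gamma\in\Gamma$. By \eqref{eq:ratio}, the quotient $w_r(\gamma x,\gamma y)/w_r(x,y)$ tends to $1$ as $y\to x$, uniformly in $r$. Outside any neighborhood of $x$, its numerator and denominator are bounded uniformly in $r$. Consequently the probability measures $u_r(x,y)^2\,d\mu(y)$ converge to the Dirac mass at $x$, and
\[
\norm{w_r(\gamma x,\gamma\,\cdot)-w_r(x,\cdot)}_{L^2(\mu)}=o(Z_r(x)).
\]
Since $\mu$ is invariant, normalizing gives $\norm{u_r(\gamma x,\gamma\,\cdot)-u_r(x,\cdot)}_{L^2(\mu)}\to0$. By dominated convergence, the unit vectors $u_r\in L^2(\mu\times\mu)$ are almost invariant under the diagonal action.

By Fact \ref{fact:T}, their orthogonal projections $\bar u_r$ to the invariant vectors satisfy $\norm{\bar u_r-u_r}_2\to0$. Truncating $\bar u_r^2$ at a sufficiently large height, we obtain bounded invariant kernels $p_r\ge0$ with
\[
\norm{p_r}_1\le1,\qquad\norm{p_r-u_r^2}_1\to0.
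\]
The operator $T_r\psi(x)=\int p_r(x,y)\psi(y)\,d\mu(y)$ is compact and commutes with $\Gamma$. The spectral theorem for $T_rT_r^*$ shows that its range lies in the closed span of the finite-dimensional invariant subspaces.

For continuous $\psi$ we have $T_r\psi\to\psi$ in $L^1$, by the convergence to Dirac masses. By ergodicity $T_r1$ is the constant $\norm{p_r}_1$, so $|T_r\psi|\le\sup|\psi|$. Hence $T_r\psi\to\psi$ in $L^2$ as well, and the lemma follows.
\end{proof}

\begin{fact}[Mackey \cite{Mac}]\label{fact:Mackey}
Let a countable group $\Gamma$ act ergodically on a standard probability space, preserving the measure. Suppose that the finite-dimensional invariant subspaces span a dense subspace of $L^2$. Then the action is measurably isomorphic to the action on some $K/L$ with Haar measure, where $K$ is a compact metrizable group, $L$ is a closed subgroup, and $\Gamma$ acts through a homomorphism $\Gamma\to K$ with dense image.
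\end{fact}

Apply this to $(M,\mu)$. After dividing by $\bigcap_{k}kLk^{-1}$, we may assume that $L$ contains no nontrivial normal subgroup of $K$. It remains to show that $K$ is a Lie group and that $\dim K/L\le m$.

\subsection{Difference quotients}

Give $K$ its Haar probability measure. The action of $\Gamma$ on $K$ by left translations is ergodic, since $\Gamma$ has dense image. Let $f:K\to M\subset\R^q$ be the composition of $K\to K/L$ with the isomorphism above, and put
\[
f_h(k)=f(kh),\qquad h\in K.
\]
These maps have the following properties.
\begin{enumerate}
\item For each $h$ and $\gamma$, we have $f_h(\gamma k)=\gamma f_h(k)$ for almost every $k$.
\item If $hL=h'L$ then $f_h=f_{h'}$. Otherwise $f_h(k)\ne f_{h'}(k)$ for almost every $k$, because the isomorphism is injective on a conull subset of $K/L$.
\item The map $h\mapsto f_h$ is continuous for convergence in measure. By Lusin's theorem, this holds for the right translates of any measurable function on $K$.
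\end{enumerate}

For $v:K\to\R^q$, we write $\norm{v}_f$ for the \emph{function} $k\mapsto\norm{v(k)}_{f(k)}$, and $P_fv$ for the map $k\mapsto P_{f(k)}v(k)$. Convergence in measure means the same for $\norm{\cdot}_f$ as for $|\cdot|$, since it can be tested by almost everywhere convergence of subsequences.

Let $\cH$ be the Hilbert space of measurable maps $v$ with $v(k)\in T_{f(k)}M$ and $\int\norm{v}_f^2\,dk<\infty$. The formula $(\gamma v)(\gamma k)=D_{f(k)}\gamma\,v(k)$ defines an orthogonal representation of $\Gamma$ on $\cH$. Put $V=\cH^\Gamma$. By ergodicity, the pointwise inner product of two elements of $V$ is constant. An orthonormal family in $V$ is therefore orthonormal at almost every point, and we get
\begin{equation}\label{eq:V}
\dim V\le m,\qquad\text{and $\norm{v}_f$ is constant for each $v\in V$.}
\end{equation}

\begin{lemma}\label{lem:key}
Let $h_n,h_n'\to e$ in $K$ with $h_nL\ne h_n'L$, and put $\Delta_n=f_{h_n'}-f_{h_n}$. Let $r_n\ge0$ be arbitrary numbers. Then, along a subsequence,
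\[
\frac{\Delta_n}{r_n+\norm{\Delta_n}_f}
\]
converges almost everywhere to an element of $V$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $f_{h_n}$ and $f_{h_n'}$ converge to $f$ almost everywhere. Fix $\gamma\in\Gamma$. For almost every $k$, we may apply \eqref{eq:C1} and \eqref{eq:ratio} with $x=f(k)$, $y=f_{h_n}(k)$ and $z=f_{h'_n}(k)$. By equivariance this gives
\begin{align*}
\Delta_n(\gamma k)&=D_{f(k)}\gamma\,P_{f(k)}\Delta_n(k)+o(|\Delta_n(k)|),\\
\norm{\Delta_n}_f(\gamma k)&=(1+o(1))\,\norm{\Delta_n}_f(k).
\end{align*}
Hence the vector fields $v_n=P_f\Delta_n/(r_n+\norm{\Delta_n}_f)$ satisfy $\gamma v_n-v_n\to0$ almost everywhere. Since $\norm{v_n}_f\le1$, the convergence also holds in $\cH$.

By Fact \ref{fact:T}, $\dist(v_n,V)\to0$. As $V$ is finite-dimensional, a subsequence of $v_n$ converges to some $v\in V$, in $\cH$ and almost everywhere. The first line of \eqref{eq:C1} shows that omitting $P_f$ does not change the pointwise limit.
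\end{proof}

\subsection{Completing the proof}

For a measurable function $\varphi\ge0$ on $K$, let $\med\varphi$ be the least $t$ such that $\{\varphi\le t\}$ has measure at least $1/2$. This median commutes with continuous increasing changes of variable. If $\varphi_n$ converges in measure to a constant, then $\med\varphi_n$ converges to that constant.

\begin{lemma}\label{lem:nss}
The group $K$ is a Lie group.
\end{lemma}

\begin{proof}
Put $s(h)=\med\norm{f_h-f}_f$. Then $s(h)=0$ exactly when $h\in L$, and $s(h)\to0$ as $h\to e$. We claim that
\begin{equation}\label{eq:double}
s(h_n^2)/s(h_n)\to2\qquad\text{whenever } h_n\to e \text{ and } h_n\notin L.
\end{equation}
It suffices to prove this along some subsequence of any given sequence. Put $\Delta_n=f_{h_n}-f$ and $r_n=s(h_n)$. By Lemma \ref{lem:key}, we may assume that $\Delta_n/(r_n+\norm{\Delta_n}_f)$ converges almost everywhere to some $v\in V$. The functions $\norm{\Delta_n}_f/(r_n+\norm{\Delta_n}_f)$ have median $1/2$, and they converge to $\norm{v}_f$, which is constant by \eqref{eq:V}. So this constant is $1/2$. It follows that $\norm{\Delta_n}_f/r_n\to1$ and
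\[
\Delta_n/r_n\to w:=2v\quad\text{almost everywhere},\qquad\norm{w}_f=1.
\]

Now observe that
\[
f_{h_n^2}(k)-f(k)=\Delta_n(kh_n)+\Delta_n(k).
\]
Right translations preserve Haar measure, so $\Delta_n(kh_n)/r_n-w(kh_n)\to0$ in measure. Also $w(kh_n)\to w(k)$ in measure, since $h_n\to e$. Thus $(f_{h_n^2}-f)/r_n\to2w$ in measure. Taking medians of the norms proves \eqref{eq:double}.

By \eqref{eq:double}, there is a neighborhood $U$ of $e$ on which $s(h)\le1$ and $s(h^2)\ge\frac32s(h)$. If all powers of $h$ lie in $U$, then
\[
(3/2)^js(h)\le s(h^{2^j})\le1\qquad\text{for all } j\geq 0,
\]
so $h\in L$. By the Peter--Weyl theorem, $U$ contains the kernel of a finite-dimensional unitary representation of $K$. This kernel is a normal subgroup contained in $L$, so it is trivial. Hence $K$ is isomorphic to a closed subgroup of a unitary group.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lie}]
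Only the bound on the dimension is left. Let $\mathfrak p$ be a linear complement to the Lie algebra of $L$ in that of $K$, equipped with a Euclidean norm. Suppose that $\dim\mathfrak p>m$. For small nonzero $X\in\mathfrak p$, the cosets $\exp(X)L$ and $\exp(-X)L$ are distinct. So we can define
\[
\Delta_X=f_{\exp X}-f_{\exp(-X)},\qquad v_X=\frac{P_f\Delta_X}{\norm{\Delta_X}_f}\in\cH .
\]
The map $X\mapsto v_X$ is odd. It is continuous on a punctured neighborhood of $0$, by property (3) of the maps $f_h$ and dominated convergence.

Compose this map with the orthogonal projection $\cH\to V$. Since $\dim V<\dim\mathfrak p$ by \eqref{eq:V}, the Borsuk--Ulam theorem gives a zero of the composition on every small sphere about the origin in $\mathfrak p$. We thus find nonzero $X_n\to0$ with $v_{X_n}\perp V$.

Apply Lemma \ref{lem:key} with $r_n=0$. Along a subsequence, $\Delta_{X_n}/\norm{\Delta_{X_n}}_f$ converges almost everywhere to some $v\in V$, and $\norm{v}_f=1$. By dominated convergence, $v_{X_n}\to v$ in $\cH$. Then $v$ is a unit vector of $V$ orthogonal to $V$, which is impossible. Therefore $\dim K/L=\dim\mathfrak p\le m$.
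\end{proof}

\end{document}
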